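\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\Av}{\mathbb{E}}
\DeclareMathOperator{\Nr}{Nr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\diag}{diag}
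\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Planes in four space without splitting conditions]
{Planes in four space and their CM points without splitting conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A rational plane in four-space determines a point of the Grassmannian and
four CM points. Aka, Einsiedler and Wieser conjectured that these
equidistribute jointly as the discriminant $D$ grows, and proved it under
two splitting conditions. We prove the conjecture for all discriminants,
with error term $D^{-\delta/\log\log D}$. We obtain the same for the
conjecture of Aka, Einsiedler and Shapira on integer points on spheres and
their orthogonal lattices. Measure rigidity is replaced by a counting
argument at many split primes. These primes are supplied by the recent
zero-free half-plane for Dirichlet $L$-functions.
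\end{abstract}
\maketitle

\section{Introduction}

The discriminant of a rational plane $L\subset\R^4$ is the squared covolume
of the lattice $L(\Z)=L\cap\Z^4$. Let $\cR_D$ be the finite set of
\emph{oriented} rational planes of discriminant $D$. By \cite{AEW}, it is
non-empty exactly when $D$ lies in
\[
\mathbb{D}=\{D\in\mathbb{N}: D\not\equiv 0,7,12,15 \bmod 16\}.
\]

Identify $\Q^4$ with the algebra $\HH$ of Hamiltonian quaternions and $\Q^3$
with the space $\HH_0$ of pure quaternions. If $v_1,v_2$ is a positive basis
of $L(\Z)$, the \textbf{Klein vectors} of $L\in\cR_D$ are
\begin{equation}\label{eq:klein}
a_1=v_1\overline{v_2}-\tfrac12\Tr(v_1\overline{v_2}),\qquad
a_2=\overline{v_2}v_1-\tfrac12\Tr(\overline{v_2}v_1).
\end{equation}
They lie in $\Z^3$ and have length $\sqrt D$. The pair of their directions
identifies the Grassmannian of oriented planes with $\Sp\times\Sp$.

For non-zero $v\in\Z^3$ put $\Lambda_v=v^\perp\cap\Z^3$. Left multiplication
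by $a_1/\sqrt D$ is a complex structure on the planes spanned by $L(\Z)$,
$L^\perp(\Z)$ and $\Lambda_{a_1}$. Left multiplication by $a_2/\sqrt D$ is
one on the plane spanned by $\Lambda_{a_2}$. Each of these four lattices
therefore has a shape $[\,\cdot\,]$ in the modular surface
$Y=\SL_2(\Z)\backslash\mathbb{H}^2$. As in \cite{AEW}, the first two shapes
are the \textbf{geometric CM points} of $L$ and the last two are its
\textbf{accidental CM points}. We set
\[
\mathbf{z}(L)=\Big(\frac{a_1}{\sqrt D},\frac{a_2}{\sqrt D},[L(\Z)],
[L^\perp(\Z)],[\Lambda_{a_1}],[\Lambda_{a_2}]\Big)\in
Z:=\Sp\times\Sp\times Y^4.
\]
Spheres, modular surfaces and their products carry their uniform probability
measures.

\begin{conjecture}[Aka, Einsiedler, Wieser]\label{conj}
The points $\mathbf{z}(L)$, $L\in\cR_D$, equidistribute in $Z$ as
$D\to\infty$ in $\mathbb{D}$.
\end{conjecture}

This is the oriented form of \cite[Conj.~1.1]{AEW}. The original statement
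follows from it on dividing $\Sp\times\Sp$ by $\pm1$ and each copy of $Y$ by
$z\mapsto-\overline z$. The main theorem of \cite{AEW} proves the conjecture,
without a rate, along those $D$ for which $-D$ is a non-zero square modulo
two fixed odd primes. We remove both conditions and obtain a rate.

\begin{theorem}[Equidistribution for all discriminants]\label{thm:main}
Conjecture~\ref{conj} is true. Moreover, there is an absolute constant
$\delta>0$ such that for all $\varphi\in C_c^\infty(Z)$ and all
$D\in\mathbb{D}$ with $D\geq16$,
\[
\frac1{|\cR_D|}\sum_{L\in\cR_D}\varphi(\mathbf{z}(L))
=\int_Z\varphi+O_\varphi\big(D^{-\delta/\log\log D}\big).
\]
\end{theorem}

The error term falls short of a power saving only because of the interaction
between $a_i$ and $\Lambda_{a_i}$.

\begin{theorem}[Power saving]\label{thm:power}
For each $i\in\{1,2\}$ delete one of the two coordinates $a_i/\sqrt D$ and
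$[\Lambda_{a_i}]$ from $\mathbf{z}(L)$. The resulting quadruples
equidistribute with error $O_\varphi(D^{-\delta})$ for smooth compactly
supported $\varphi$. This covers the plane together with its two geometric
CM points, and it covers the four CM points.
\end{theorem}

Our treatment of this interaction also settles the conjecture of Aka,
Einsiedler and Shapira \cite[Conj.~1.1]{AES}, with the same rate.

\begin{theorem}[Orthogonal lattices]\label{thm:aes}
Let $D\geq16$ with $D\not\equiv0,4,7\bmod 8$, and let
$\varphi\in C_c^\infty(\Sp\times Y)$. The average of
$\varphi(v/\sqrt D,[\Lambda_v])$ over the primitive $v\in\Z^3$ of length
$\sqrt D$ is $\int\varphi+O_\varphi(D^{-\delta/\log\log D})$.
\end{theorem}

All three theorems use the following result, which is due to OpenAI
\cite{OAI}; see also \cite{Liu}.

\begin{theorem}[Zero-free half-plane]\label{thm:qrh}
No Dirichlet $L$-function vanishes in the half-plane $\Re z>7/8$.
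\end{theorem}

Theorem~\ref{thm:qrh} is a recent preprint, and it is the only input we take
from outside the refereed literature. We use it once, to produce split primes
in Lemma~\ref{lem:primes}, and any fixed zero-free half-plane would do.
Section~\ref{sec:comments} records what our argument gives without it.

Equidistribution in a single factor goes back to Linnik and to Duke
\cite{Duke}. The joint results in \cite{AES,AEW}, and their recent analogue
for a form of signature $(1,3)$ in \cite{AAW}, rest on the joinings theorem
of Einsiedler and Lindenstrauss \cite{EL}. They need fixed split primes and
give no rate. An effective result for the triples
$(L,[L(\Z)],[L^\perp(\Z)])$, joint with Luethi and Michel, is announced in
the introduction of \cite{AEW}.

Analytic methods have so far been limited to two factors; see the discussion
in \cite[\S1]{AAW}. Blomer and Brumley \cite{BB} treated two distinct
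quaternion algebras under the generalized Riemann hypothesis. Blomer, Brumley
and Radziwi\l\l\ \cite{BBR} needed only a small zero-free region for the
quadratic character. Their work and Theorem~\ref{thm:qrh} together give the
conjecture of \cite{AES} for square-free $D$, with an error term no smaller
than $(\log\log D)^{-1/2}$. Kim \cite{Kim} has used Theorem~\ref{thm:qrh} to
prove the mixing conjecture of Michel and Venkatesh in qualitative form.

\begin{remark}[On the proof]
As observed in \cite{AEW}, the set $\cR_D$ is a union of orbits of pairs
$(s,t)$ of ideal classes, which move the six coordinates by
\[
s,\quad t,\quad st^{-1},\quad st,\quad s^2,\quad t^2 .
\]
Three applications of the Cauchy--Schwarz inequality, in the manner of
Gowers \cite{Gowers}, separate a geometric CM point from all other
coordinates. It then remains to separate $s$ from $s^2$.

For this we translate $s$ by ideals above the divisors of a product $N$ of
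many split primes, and list the values of a test function. On the sphere
there are only about $N$ essentially different lists. On the modular surface
the speed is doubled, and two random lists are correlated with probability at
most about $N^{-5/4}$. So knowing the first list gives almost no information
on the second.

Averaging over such a cube of translations, and bounding high moments of the
correlation for the Haar measure, are ideas of Kim \cite[Prop.~5.1]{Kim}. He
works at a fixed threshold and selects the primes according to the test
functions. We prove a quantitative bound, with a weaker exponent, for
arbitrary split primes in a dyadic interval, and we play it against the
number of lists on the sphere. The use of Duke's theorem with level and with
genus twists in problems of this type is taken from \cite{BBR}.
\end{remark}

\subsection{Outline of the paper}
\begin{itemize}
\item Section~\ref{sec:klein} recalls facts on the Klein map.
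\item Section~\ref{sec:adelic} states an adelic version
(Theorem~\ref{thm:packets}) of the main theorem.
\item Section~\ref{sec:deduction} deduces Theorems~\ref{thm:main},
\ref{thm:power} and~\ref{thm:aes} from it.
\item Section~\ref{sec:proof} proves Theorem~\ref{thm:packets}.
\item Section~\ref{sec:comments} contains further comments.
\item Appendix~\ref{app:duke} proves the form of Duke's theorem that we need.
\end{itemize}
Implied constants are absolute, except that they may depend on $\eps$ in
bounds containing $D^\eps$, and on $\varphi$ where indicated. The symbol
$\Av$ denotes an average over a finite set.

\section{The Klein map and CM points}\label{sec:klein}

Let $m_i$ be the greatest common divisor of the coordinates of $a_i$. We
quote the following from \cite[\S\S2, 3, 7]{AEW}.
\begin{enumerate}
\item[(K1)] The map $L\mapsto v_1\wedge v_2$ is a bijection from $\cR_D$ to
the set of primitive pure wedges of squared length $D$ in
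$\bigwedge^2\Z^4$. The formulas \eqref{eq:klein} define a linear isomorphism
$\bigwedge^2\HH\to\HH_0\oplus\HH_0$, and
\[
L=\{x:a_1x=xa_2\},\qquad L^\perp=\{x:a_1x=-xa_2\}.
\]
\item[(K2)] We have $|\cR_D|=D^{1+o(1)}$ for $D\in\mathbb{D}$. The number of
vectors of length $\sqrt n$ in $\Z^3$ is $\ll n^{1/2+\eps}$.
\item[(K3)] The primitive binary forms attached to $L(\Z)$ and $L^\perp(\Z)$
have discriminant of size $\asymp D/(m_1m_2)^2$. If $v\in\Z^3$ is primitive,
the primitive form attached to $\Lambda_v$ has discriminant of size
$\asymp\|v\|^2$.
\end{enumerate}

Put $E=\Q(\sqrt{-D})$. Let $\sqrt{-D}$ act by left multiplication by $a_1$ on
$L(\Z)$, $L^\perp(\Z)$ and $\Lambda_{a_1}$, and by left multiplication by
$a_2$ on $\Lambda_{a_2}$. Each of these is then a
$\Z[\sqrt{-D}]$-lattice in a one-dimensional $E$-vector space. The
discriminant of its multiplier ring is that of the attached primitive form
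\cite[\S7]{Cox}.

Let a pair $(g_1,g_2)$ of invertible quaternions act on $\HH$ by
$x\mapsto g_1xg_2^{-1}$. Let it act on $\bigwedge^2\HH$ by the induced map
multiplied by $\Nr(g_2)/\Nr(g_1)$. Since $\overline g=\Nr(g)g^{-1}$, the
isomorphism in (K1) turns this action into
\begin{equation}\label{eq:equiv}
(a_1,a_2)\mapsto(g_1a_1g_1^{-1},\,g_2a_2g_2^{-1}).
\end{equation}
The same holds after any extension of scalars.

\section{The adelic formulation of the theorem}\label{sec:adelic}

\subsection{The spaces}
Let $(B,R)$ be either $(\HH,\Z^4)$ or $(\Mat_2(\Q),\Mat_2(\Z))$. Let $\G$ be
the projective group of units of $B$, and let $K=\prod_pK_p$ be the image of
$\widehat R^\times$ in $\G(\A_f)$. We have $R_p\cong\Mat_2(\Z_p)$, except
when $B=\HH$ and $p=2$. In all cases $\Nr(R_p^\times)=\Z_p^\times$.

We also have class number one:
\begin{equation}\label{eq:classno}
(B\otimes\A_f)^\times=B^\times\widehat R^\times .
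\end{equation}
For $\Mat_2$ and for the Hurwitz order this is classical. It passes to
$R=\Z^4$ because $R_2^\times$ is the kernel of the reduction of the $2$-adic
Hurwitz units to $\mathbb{F}_4^\times$, and the global Hurwitz units map onto
$\mathbb{F}_4^\times$.

The group $\G(\R)$ acts transitively by conjugation on
$\mathcal{D}=\{J\in B\otimes\R:J^2=-1\}$. The stabilizer of a base point is a
circle $K_\infty$. Put
\[
X=\G(\Q)\backslash\big(\mathcal{D}\times\G(\A_f)\big)
=\G(\Q)\backslash\G(\A)/K_\infty ,
\]
with its natural probability measure. For $g\in\G(\A_f)$ and a function $f$
on $X$ we write $(gf)(x)=f(xg)$. By \eqref{eq:classno},
$X/K=R^\times\backslash\mathcal{D}$. For $B=\HH$ this is
$\Gamma\backslash\Sp$, where $\Gamma=R^\times/\{\pm1\}$ has order four. For
$B=\Mat_2$ it is $Y$: a point $J$ gives the shape of $\Z^2$ for the complex
structure $J$.

Let $U\subset K$ be an open subgroup. A \emph{test function of level $U$} is
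a real function on $X/U$ which is smooth in the variable $J$ and constant
outside a compact set. We put
\[
\cS(f)=\max_{0\leq j\leq\ell}\ \sup|\nabla^jf|,
\]
where $\ell\geq1$ is an absolute constant fixed in
Proposition~\ref{prop:duke}. This norm is invariant under $\G(\A_f)$, and the
Leibniz rule gives
\begin{equation}\label{eq:leibniz}
\cS(f_1\cdots f_k)\leq k^\ell\,\cS(f_1)\cdots\cS(f_k).
\end{equation}

\subsection{Packets and the adelic result}
The group
\[
A=\A_{E,f}^\times/E^\times\A_f^\times
\]
is compact and abelian, and we give it the Haar probability measure. Note
that $\overline s=s^{-1}$ in $A$. An embedding $\iota:E\to B$ defines an order
$\cO_\iota=\iota^{-1}(R)$ and a map
\[
x_\iota:A\to X,\qquad x_\iota(s)=\big[\iota(\sqrt{-D})/\sqrt D,\ \iota(s)\big].
\]
It satisfies $x_\iota(st)=x_\iota(s)\iota(t)$ for $t\in\A_{E,f}^\times$. We
call $\iota$ \emph{admissible} if
\[
\sqrt{-D}\in\cO_\iota\quad\text{and}\quad|\disc\cO_\iota|\geq D^{1/2}.
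\]

If $M$ is a lattice in a one-dimensional $E$-vector space, a basis of $M$
gives an embedding $\iota:E\to\Mat_2(\Q)$. Then $\cO_\iota$ is the multiplier
ring of $M$, and the image of $x_\iota(s)$ in $Y$ is the shape of the lattice
$sM$ with completion $s\widehat M$.

\begin{theorem}[Equidistribution of packets]\label{thm:packets}
There is an absolute constant $\delta>0$ with the following property. Let
$D\geq16$. Let $\iota_1,\iota_2$ be admissible embeddings into $\HH$ and
$\iota_3,\dots,\iota_6$ admissible embeddings into $\Mat_2(\Q)$. Let $f_j$ be
test functions of level $K$ on the corresponding spaces with
$\cS(f_j)\leq1$, and put $F_j=f_j\circ x_{\iota_j}$. Then
\begin{multline*}
\int_{A^2}F_1(s)F_2(t)F_3(st^{-1})F_4(st)F_5(s^2)F_6(t^2)\,ds\,dt\\
=\prod_{j=1}^6\int f_j+O\big(D^{-\delta/\log\log D}\big).
\end{multline*}
If one of $f_1,f_5$ and one of $f_2,f_6$ is constant, the error is
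$O(D^{-\delta})$.
\end{theorem}

\section{Proof of the main theorem from the adelic version}
\label{sec:deduction}

In this section $R=\Z^4\subset\HH$. The group $\Gamma^2$ acts on $\cR_D$ as
in \eqref{eq:equiv} and does not change the four shapes. So $\mathbf{z}$
induces a map from $\Gamma^2\backslash\cR_D$ to
$(\Gamma\backslash\Sp)^2\times Y^4$.

For $L\in\cR_D$ define $\iota_1,\iota_2:E\to\HH$ by
$\iota_i(\sqrt{-D})=a_i$. Let $\iota_3,\dots,\iota_6$ be the embeddings given
by bases of $L(\Z)$, $L^\perp(\Z)$, $\Lambda_{a_1}$, $\Lambda_{a_2}$. The
next lemma is a variant of the construction in \cite[\S5]{AEW}.

\begin{lemma}[Orbits of planes]\label{lem:orbits}
The group $A^2$ acts on $\Gamma^2\backslash\cR_D$. The action preserves
$m_1$, $m_2$ and the image of the counting measure on $\cR_D$. Moreover,
$\mathbf{z}((s,t).L)$ is the image of
\[
\big(x_{\iota_1}(s),\,x_{\iota_2}(t),\,x_{\iota_3}(st^{-1}),\,
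x_{\iota_4}(st),\,x_{\iota_5}(s^2),\,x_{\iota_6}(t^2)\big).
\]
\end{lemma}

\begin{proof}
Let $w$ be the wedge of $L$ and let $s,t\in\A_{E,f}^\times$. By
\eqref{eq:classno} there are $\gamma_1,\gamma_2\in\HH^\times$, unique up to
left multiplication by $R^\times$, such that $k_1=\gamma_1\iota_1(s)$ and
$k_2=\gamma_2\iota_2(t)$ lie in $\widehat R^\times$. By \eqref{eq:equiv} the
pair $(\iota_1(s),\iota_2(t))$ fixes $w$. Hence
\[
w':=(\gamma_1,\gamma_2).w=(k_1,k_2).w .
\]
The first expression shows that $w'$ is a rational pure wedge. The second
shows that it is integral and primitive. So it defines an oriented plane
$L'=\gamma_1L\gamma_2^{-1}$ with Klein vectors
\[
a_i'=\gamma_ia_i\gamma_i^{-1}=k_ia_ik_i^{-1},
\]
and $L'\in\cR_D$. We let $(s,t).L$ be the class of $L'$.

This class depends only on the class of $L$. The embeddings attached to $L'$
are $\iota_i'=\gamma_i\iota_i\gamma_i^{-1}$, and
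\[
\gamma_1'\gamma_1\iota_1(s's)=\gamma_1'\iota_1'(s')\cdot\gamma_1\iota_1(s),
\]
with the same identity in the second factor. So we have defined an action.
The subgroups $E^\times$ and $\A_f^\times=\Q^\times\widehat\Z^\times$ act
trivially.

Conjugation by $k_i$ preserves $\widehat R$, so it preserves $m_i$ and
$\cO_{\iota_i}$. The stabilizer of $L$ in $R^\times\times R^\times$ is
$\cO_{\iota_1}^\times\times\cO_{\iota_2}^\times$. Its size is thus constant
along $A^2$-orbits, which proves the claim about the measure.

The formula for the first two coordinates holds by definition. For the
others, let $e\in E$. On $L$ we have $x\iota_2(e)=\iota_1(e)x$, and on
$L^\perp$ we have $x\iota_2(e)=\iota_1(\overline e)x$. On
$a_i^\perp\cap\HH_0$ we have $x\iota_i(e)=\iota_i(\overline e)x$. Since
$x\mapsto k_1xk_2^{-1}$ preserves $\widehat R$,
\[
\widehat{L'(\Z)}=k_1\widehat{L(\Z)}k_2^{-1}
=\gamma_1\,\iota_1(st^{-1})\widehat{L(\Z)}\,\gamma_2^{-1}.
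\]
So the $E$-linear map $x\mapsto\gamma_1x\gamma_2^{-1}$ carries
$st^{-1}L(\Z)$ to $L'(\Z)$. In the same way $(L')^\perp(\Z)$,
$\Lambda_{a_1'}$ and $\Lambda_{a_2'}$ are isomorphic to
\[
s\overline t^{\,-1}L^\perp(\Z),\qquad s\overline s^{\,-1}\Lambda_{a_1},
\qquad t\overline t^{\,-1}\Lambda_{a_2}.
\]
In $A$ these three multipliers equal $st$, $s^2$ and $t^2$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:power}]
Using a partition of unity and Fourier series in charts, we write $\varphi$
as a series of products $f_1\otimes\dots\otimes f_6$ for which the numbers
$\prod_j\cS(f_j)$ have a finite sum. For Theorem~\ref{thm:power} we take
$f_j=1$ in the deleted coordinates. So it suffices to treat one such product
with $\cS(f_j)\leq1$. By the symmetry under $\Gamma^2$ we may average $f_1$
and $f_2$ over $\Gamma$. We may also assume that $D$ is large.

Call $L$ \emph{good} if $m_1,m_2\leq D^{1/10}$. The integers $m_i$ divide
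$D$, and $D$ has $O(D^\eps)$ divisors. By (K1) and (K2), there are therefore
$O(D^{9/10+\eps})$ planes which are not good. They form a proportion
$O(D^{-1/11})$ of $\cR_D$.

Let $L$ be good. For $i=1,2$ we have $\cO_{\iota_i}=\Z[\sqrt{-D}/m_i]$. By
(K3), the other four orders have discriminant of size $\gg D^{3/5}$. So all
six embeddings are admissible. By Lemma~\ref{lem:orbits}, the average over
the good planes is a convex combination of the integrals in
Theorem~\ref{thm:packets}. Both error terms follow after decreasing $\delta$.
Conjecture~\ref{conj} follows since $C_c^\infty(Z)$ is dense in $C_c(Z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:aes}]
For a primitive vector $v$ of length $\sqrt D$ put $\iota_1(\sqrt{-D})=v$,
and let $\iota_5$ be given by a basis of $\Lambda_v$. By (K3) both embeddings
are admissible when $D$ is large. Let $s.v=\gamma_1v\gamma_1^{-1}$, where
$\gamma_1\iota_1(s)\in\widehat R^\times$. As in Lemma~\ref{lem:orbits}, this
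is a measure-preserving action of $A$ on the $\Gamma$-classes of such
vectors. The pair attached to $s.v$ is the image of
$(x_{\iota_1}(s),x_{\iota_5}(s^2))$. We decompose $\varphi$ as above and
apply Theorem~\ref{thm:packets} with $f_2=f_3=f_4=f_6=1$.
\end{proof}

\section{Proof of Theorem \ref{thm:packets}}\label{sec:proof}

\subsection{Split primes, Hecke operators and Duke's theorem}
We call a prime $p$ \emph{split} if $p\nmid2D$ and $-D$ is a square modulo
$p$. For such $p$ fix an isomorphism $E_p\cong\Q_p\times\Q_p$. Let $\varpi_p$
be the idele which is $(p,1)$ at $p$ and $1$ elsewhere. For a product $n$ of
split primes put $\varpi_n=\prod_p\varpi_p^{\ord_pn}$.

Let $\iota$ be admissible. Then $\iota$ maps
$\Z_p[\sqrt{-D}]=\Z_p\times\Z_p$ into $R_p\cong\Mat_2(\Z_p)$, so
$\iota(\varpi_p)$ is $K_p$-conjugate to $\diag(p,1)$. For a product $N$ of
split primes, the group
\[
U_\iota(N)=K\cap\iota(\varpi_N)K\iota(\varpi_N)^{-1}
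\]
is therefore conjugate to the usual Hecke congruence subgroup of level $N$.
It contains $\iota(\widehat\cO_\iota^\times)$ and has index
$N\prod_{p\mid N}(1+1/p)$ in $K$. If $f$ is $K$-invariant and $n\mid N$, then
$\iota(\varpi_n)f$ is $U_\iota(N)$-invariant.

\begin{lemma}[Spectral gap]\label{lem:hecke}
Let $U=U_\iota(N)$, let $p\nmid N$ be split and let $g=\iota(\varpi_p^n)$
with $n\geq1$. Let $T$ be the operator on $L^2(X/U)$ obtained by averaging
over $K_pgK_p$. Then $\langle gf_1,f_2\rangle=\langle Tf_1,f_2\rangle$ for
$f_1,f_2\in L^2(X/U)$. The operator $T$ is self-adjoint and fixes the
constants. On their orthogonal complement it has norm at most
$(n+1)p^{-25n/64}$.
\end{lemma}

\begin{proof}
Only the bound needs comment. The reduced norm maps the preimage of $U$ in
$\widehat R^\times$ onto $\widehat\Z^\times$. So the constants form the only
one-dimensional representation contributing to $L^2(X/U)$. On any other
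representation $T$ acts by the value of the spherical function, which is at
most $(n+1)p^{-n(1/2-\theta)}$ in absolute value. Here $\theta=7/64$ is the
bound of Kim and Sarnak \cite{KS} for the exponents of the Satake parameters.
\end{proof}

\begin{proposition}[Duke's theorem with level]\label{prop:duke}
There are absolute constants $\ell,C\geq1$ and $\kappa>0$ with the following
property. Let $\iota$ be admissible, let $N$ be a product of split primes,
and let $f$ be a test function of level $U_\iota(N)$. Then for $\nu=1,2$,
\[
\int_Af(x_\iota(s^\nu))\,ds=\int_Xf+O\big(N^CD^{-\kappa}\cS(f)\big).
\]
\end{proposition}

This follows from Waldspurger's formula and subconvexity. We give the proof
in Appendix~\ref{app:duke}.

\begin{lemma}[Many split primes]\label{lem:primes}
If $D$ is large and $P\geq(\log D)^{10}$, there are $\gg P/\log P$ split
primes in $(P,2P]$.
\end{lemma}

\begin{proof}
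Let $\eta$ be the primitive quadratic character of $E$. Fix a non-zero smooth
function $w\geq0$ supported in $(1,2)$, with Mellin transform $\widetilde w$.
The explicit formula \cite[Ch.~5]{IK} and Theorem~\ref{thm:qrh} give
\[
\sum_n\Lambda(n)\eta(n)w(n/P)=-\sum_\rho\widetilde w(\rho)P^\rho+O(\log D)
\ll P^{7/8}\log D\leq P^{39/40}.
\]
Here $\rho$ runs over the non-trivial zeros of $L(z,\eta)$, of which
$O(\log(D(2+|u|)))$ have imaginary part in $[u,u+1]$. By the prime number
theorem, $\sum_n\Lambda(n)(1+\eta(n))w(n/P)\gg P$. Higher prime powers and
primes dividing $2D$ contribute $O(P^{1/2}+\log D)$ to this sum.
\end{proof}

\subsection{The geometric CM points}
We use the Cauchy--Schwarz inequality in the following standard form.

\begin{lemma}\label{lem:cs}
Let $u,b_1,\dots,b_k$ be measurable functions from a compact abelian group to
$[-1,1]$. For each $j$ let $H_j$ be a non-empty finite family of group
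elements which leave $b_j$ invariant. Then
\[
\Big|\int u\,b_1\cdots b_k\Big|^{2^k}\leq
\Av_{\substack{h_{j,0},h_{j,1}\in H_j\\1\leq j\leq k}}\
\int\prod_{e\in\{0,1\}^k}u(yh_{1,e_1}\cdots h_{k,e_k})\,dy .
\]
\end{lemma}

\begin{proof}
Put $v=ub_1\cdots b_{k-1}$. Then
$\int vb_k=\int b_k(y)\Av_{h\in H_k}v(yh)\,dy$, and so
\[
\Big|\int vb_k\Big|^2\leq\Av_{h,h'\in H_k}\int v(yh)v(yh')\,dy .
\]
This is the claim for $k=1$. For $k>1$, raise both sides to the power
$2^{k-1}$ and use Jensen's inequality. Then apply induction to the functions
$u(yh)u(yh')$ and $b_j(yh)b_j(yh')$, $j<k$.
\end{proof}

\begin{proposition}[Separating a geometric CM point]\label{prop:geometric}
Let $\iota$ be an admissible embedding into $\Mat_2(\Q)$. Let $f$ be a test
function of level $K$ with $\int f=0$ and $\cS(f)\leq1$. Let $\cP$ be a
non-empty set of split primes in $(P,2P]$. Then for all measurable
$b_1,b_2,b_3:A\to[-1,1]$,
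\[
\Big|\int_{A^2}f(x_\iota(st^{-1}))\,b_1(t)b_2(s)b_3(st)\,ds\,dt\Big|^8
\ll|\cP|^{-1}+P^{-1/3}+P^{8C}D^{-\kappa}.
\]
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:cs} on $A^2$ with the three families
\[
(\varpi_p,1),\qquad(1,\varpi_p^{-1}),\qquad(\varpi_p,\varpi_p^{-1})
\qquad(p\in\cP).
\]
They fix $t$, $s$ and $st$ respectively, and they multiply $st^{-1}$ by
$\varpi_p$, $\varpi_p$ and $\varpi_p^2$.

Given six primes $p_{j,e}\in\cP$, where $j\in\{1,2,3\}$ and $e\in\{0,1\}$,
put $g_{j,e}=\iota(\varpi_{p_{j,e}})$ for $j=1,2$ and
$g_{3,e}=\iota(\varpi_{p_{3,e}}^2)$. Define
\[
\Phi_0=f,\qquad\Phi_j=(g_{j,0}\Phi_{j-1})\cdot(g_{j,1}\Phi_{j-1}).
\]
The lemma bounds our eighth power by the average of
$\int_A\Phi_3(x_\iota(s))\,ds$ over all choices of the six primes. The
choices with a repeated prime contribute $O(|\cP|^{-1})$.

Suppose that the primes are distinct. Then $\Phi_3$ has level $U_\iota(N)$
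with $N\leq(2P)^8$. By Proposition~\ref{prop:duke} and \eqref{eq:leibniz}, we
may replace the integral by $\int_X\Phi_3$ at the cost of
$O(P^{8C}D^{-\kappa})$. Both $\Phi_{j-1}$ and $g_{j,1}\Phi_{j-1}$ have level
prime to $p_{j,0}$. So Lemma~\ref{lem:hecke} gives
\[
\int_X\Phi_j=\Big(\int_X\Phi_{j-1}\Big)^2+O(P^{-1/3}).
\]
As $\int\Phi_0=0$ and $|\Phi_j|\leq1$, we get $\int_X\Phi_3\ll P^{-1/3}$.
\end{proof}

\subsection{A moment estimate}\label{sec:moment}
Let $\iota'$ be an admissible embedding into $\Mat_2(\Q)$. Let $g$ be a real
$K$-invariant function on $X$ with $|g|\leq1$ and $\int g=0$. Let
$P\geq3^{32}$, and let $p_1,\dots,p_r$ be distinct split primes in $(P,2P]$.
Put $N_i=p_1\cdots p_i$ and $g_n=\iota'(\varpi_n^2)g$. For $0\leq i\leq r$
define a function on $X\times X$ by
\[
W_i(x,y)=\Av_{n\mid N_i}g_n(x)g_n(y).
\]
It measures the correlation of the lists $(g_n(x))_n$ and $(g_n(y))_n$.

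\begin{proposition}[Lists are rarely correlated]\label{prop:moment}
For $k=625\log P$ we have
\[
\int_{X\times X}|W_r|^k\leq k^kP^{-5r/4}.
\]
\end{proposition}

\begin{proof}
Put $\tau=1/500$ and $\omega=P^{-3/4}$. Let $h_i=\iota'(\varpi_{p_i}^2)$, and
let $T_i$ be the operator of Lemma~\ref{lem:hecke} for $h_i$ at level
$U_{\iota'}(N_{i-1}^2)$. On functions of mean zero it has norm at most
$3P^{-25/32}\leq\omega$.

We start with an elementary inequality. For $a,b\geq0$ and $q>0$,
\begin{equation}\label{eq:elementary}
\Big(\frac{a+b}2\Big)^q\leq e^{-9\tau q}(a^q+b^q)+e^{\tau q/10}(ab)^{q/2}.
\end{equation}
Indeed, $\cosh(10\tau)\leq e^{50\tau^2}=e^{\tau/10}$. Say $b\leq a$. If
$b\leq e^{-20\tau}a$, then
$\frac{a+b}2\leq e^{-10\tau}\cosh(10\tau)\,a\leq e^{-9\tau}a$. Otherwise
$\frac{a+b}2\leq\cosh(10\tau)\sqrt{ab}$.

\medskip
\emph{Step 1: one variable.} Let $\cV_i$ be the set of functions
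$\Av_{n\mid N_i}c_ng_n$ with $c_n\in[-1,1]$. They are bounded by $1$ and have
mean zero. Put $u_q(i)=\sup_{v\in\cV_i}\int|v|^q$. We claim that
\begin{equation}\label{eq:onevar}
u_q(i)\leq q^qe^{-\tau qi}\qquad\text{for all real $q$ with }2\leq q\leq k/2.
\end{equation}

Every $v\in\cV_i$ with $i\geq1$ can be written as $v=\frac12(v_0+h_iv_1)$
with $v_0,v_1\in\cV_{i-1}$. Hence
\[
u_2(i)\leq\tfrac12(1+\omega)u_2(i-1)\leq e^{-1/3}u_2(i-1).
\]
Since $u_q(i)\leq u_2(i)\leq e^{-i/3}$, this proves \eqref{eq:onevar} when
$q\leq1/(3\tau)$.

For the remaining $q$ we use induction on $i$, for all $q$ at once. The case
$i=0$ is trivial. By Lemma~\ref{lem:hecke},
\[
\big\langle|v_0|^{q/2},h_i|v_1|^{q/2}\big\rangle
\leq u_{q/2}(i-1)^2+\omega u_q(i-1).
\]
Together with \eqref{eq:elementary} this gives
\begin{equation}\label{eq:recursion}
u_q(i)\leq2e^{-9\tau q}u_q(i-1)
+e^{\tau q/10}\big(u_{q/2}(i-1)^2+\omega u_q(i-1)\big).
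\end{equation}
By the induction hypothesis for $q$ and $q/2$, the right side is at most
$q^qe^{-\tau qi}$ times
\begin{equation}\label{eq:bracket}
2e^{-8\tau q}+e^{11\tau q/10}\,2^{-q}+e^{11\tau q/10}\,\omega .
\end{equation}
As $\tau q>1/3$, the first two terms are each less than $1/4$. As
$\tau q\leq\frac58\log P$, the third is at most
$P^{11/16-3/4}\leq1/9$. This proves \eqref{eq:onevar}.

\medskip
\emph{Step 2: two variables.} Put $M(i)=\int|W_i|^k$. We have
$W_i=\frac12(W_{i-1}+(h_i,h_i)W_{i-1})$. Let
\[
\Phi=|W_{i-1}|^{k/2},\qquad\Phi_1(x)=\int\Phi(x,y)\,dy,\qquad\mu=\int\Phi.
\]
For each $x$ the function $W_{i-1}(x,\cdot)$ lies in $\cV_{i-1}$. Hence
$0\leq\Phi_1\leq u_{k/2}(i-1)$.

Since $\Phi$ is symmetric, we have the orthogonal decomposition
\[
\Phi(x,y)=\mu+(\Phi_1(x)-\mu)+(\Phi_1(y)-\mu)+\Phi'(x,y),
\]
where $\Phi'$ has mean zero in each variable. The function $\Phi$ is
invariant under $U_{\iota'}(N_{i-1}^2)$ in each variable separately.
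Therefore
\begin{align*}
\langle\Phi,(h_i,h_i)\Phi\rangle
=\langle\Phi,(T_i\otimes T_i)\Phi\rangle
&\leq\mu^2+2\omega\|\Phi_1-\mu\|_2^2+\omega^2\|\Phi'\|_2^2\\
&\leq\|\Phi_1\|_2^2+\omega^2\|\Phi\|_2^2\\
&\leq u_{k/2}(i-1)^2+\omega^2M(i-1).
\end{align*}
Thus \eqref{eq:recursion} holds for $q=k$ with $M$ in place of $u_k$ and
$\omega^2$ in place of $\omega$. The last term of \eqref{eq:bracket} becomes
$P^{11/8-3/2}\leq1/9$. Using \eqref{eq:onevar} for $q=k/2$, we obtain
$M(i)\leq k^ke^{-\tau ki}$ by induction on $i$. Finally,
$e^{-\tau k}=P^{-5/4}$.
\end{proof}

\subsection{The accidental CM points}

\begin{proposition}[Separating $s$ from $s^2$]\label{prop:accidental}
Let $\iota$ and $\iota'$ be admissible embeddings into $\HH$ and $\Mat_2(\Q)$
respectively. Let $f$ and $g$ be test functions on $\Gamma\backslash\Sp$ and
$Y$ with $\cS(f),\cS(g)\leq1$ and $\int g=0$. Let $P\geq3^{32}$. Suppose that
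$(P,2P]$ contains $r\geq1$ split primes $p_1,\dots,p_r$ and that
\begin{equation}\label{eq:size}
(2P)^{(2C+2)r}\leq D^\kappa .
\end{equation}
Then
\[
I:=\int_Af(x_\iota(s))\,g(x_{\iota'}(s^2))\,ds\ll(\log P)^{1/2}e^{-r/13000}.
\]
\end{proposition}

\begin{proof}
Put $N=p_1\cdots p_r$. For $n\mid N$ let
\[
F_n(s)=f(x_\iota(s\varpi_n)),\qquad
G_n(s)=g(x_{\iota'}(s^2\varpi_n^2))=g_n(x_{\iota'}(s^2)),
\]
in the notation of Section~\ref{sec:moment}. By translation invariance,
$I=\int_A\Av_{n\mid N}F_nG_n$. Put
\[
W(s,s')=\Av_{n\mid N}G_n(s)G_n(s').
\]
Let $k=625\log P$ and let $q$ be the least even integer with $q\geq k$. Then
$q\leq650\log P$.

\medskip
\emph{Step 1: moments on the packet.} Expanding the power gives
\[
\int_{A^2}W^q=\Av_{n_1,\dots,n_q\mid N}
\Big(\int_A(g_{n_1}\cdots g_{n_q})(x_{\iota'}(s^2))\,ds\Big)^2 .
\]
The product $g_{n_1}\cdots g_{n_q}$ is a test function of level
$U_{\iota'}(N^2)$. It is bounded by $1$, and its norm is at most $q^\ell$ by
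\eqref{eq:leibniz}. By Proposition~\ref{prop:duke} and \eqref{eq:size}, the
inner integral differs from the integral over $X$ by
$O(q^\ell N^{2C}D^{-\kappa})=O(q^\ell P^{-2r})$. Since $|W_r|\leq1$,
Proposition~\ref{prop:moment} yields
\begin{equation}\label{eq:packetmoment}
\int_{A^2}W^q=\int_{X\times X}W_r^q+O(q^\ell P^{-2r})\ll k^kP^{-5r/4}.
\end{equation}

\medskip
\emph{Step 2: there are few lists on the sphere.} Let $U=U_\iota(N)$. Its
index in $K$ is at most $(3P)^r$. Choose coset representatives $\xi$ for
$K/U$. By \eqref{eq:classno}, every point $x_\iota(s)U$ has the form
$[J,\xi]U$ with $J\in\Sp$. Then $F_n(s)=f([J,\xi\iota(\varpi_n)])$, and for
fixed $\xi$ this is a $1$-Lipschitz function of $J$.

Put $\sigma=P^{-r/20}$ and cover $\Sp$ by $O(\sigma^{-2})$ sets of diameter
at most $\sigma$. Sorting $s$ according to $\xi$ and to the set containing
$J$, we partition $A$ into non-empty measurable sets $A_1,\dots,A_m$, where
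\begin{equation}\label{eq:cells}
m\ll\sigma^{-2}(3P)^r\leq P^{23r/20}.
\end{equation}
On each $A_j$, every $F_n$ varies by at most $\sigma$.

\medskip
\emph{Step 3: comparison.} Choose $s_j\in A_j$, and write $|A_j|$ for the
measure of $A_j$. By the Cauchy--Schwarz inequality in $n$,
\[
|I|\leq\sigma+\sum_{j=1}^m\Big|\Av_{n\mid N}F_n(s_j)\int_{A_j}G_n\Big|
\leq\sigma+\sum_{j=1}^m\Big(\int_{A_j\times A_j}W\Big)^{1/2}.
\]
Put $\beta_j=\int_{A_j\times A_j}W^q$. By H\"older's inequality the $j$-th
term is at most $|A_j|^{1-1/q}\beta_j^{1/(2q)}$. We apply H\"older's
inequality again to the sum over $j$, with the weights
$1-\frac1q$, $\frac1{2q}$, $\frac1{2q}$. Since $\sum_j|A_j|=1$ and
$\sum_j\beta_j\leq\int_{A^2}W^q$, this gives
\[
|I|\leq\sigma+\Big(m\int_{A^2}W^q\Big)^{1/(2q)} .
\]
By \eqref{eq:packetmoment} and \eqref{eq:cells},
\[
|I|\ll P^{-r/20}+\big(k^kP^{-r/10}\big)^{1/(2q)}
\ll(\log P)^{1/2}e^{-r/13000}.\qedhere
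\]
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:packets}]
We may assume that $D$ is large. First take $P=D^{\kappa/(16C)}$, and let
$\cP$ be the set of all split primes in $(P,2P]$. By Lemma~\ref{lem:primes},
the right side in Proposition~\ref{prop:geometric} is $O(D^{-8\delta_1})$ for
an absolute constant $\delta_1>0$. We apply that proposition to
$\frac12(f_3-\int f_3)$ with
\[
b_1(t)=F_2(t)F_6(t^2),\qquad b_2(s)=F_1(s)F_5(s^2),\qquad b_3=F_4 .
\]
This replaces $F_3$ by the constant $\int f_3$. After the substitution
$t\mapsto t^{-1}$, a second application replaces $F_4$ by $\int f_4$. So the
integral in the theorem equals
\begin{equation}\label{eq:split}
\int f_3\cdot\int f_4\cdot\int_AF_1(s)F_5(s^2)\,ds\cdot
\int_AF_2(t)F_6(t^2)\,dt+O(D^{-\delta_1}).
\end{equation}
If $f_1$ or $f_5$ is constant, Proposition~\ref{prop:duke} evaluates the
integral over $s$ with error $O(D^{-\kappa})$. The same holds for the
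integral over $t$. This proves the last claim of the theorem.

In general write $f_5=\int f_5+2g$, so that $\int g=0$ and $\cS(g)\leq1$. The
constant term is covered by the previous paragraph. For $g$ we take
\[
P=(\log D)^{10},\qquad
r=\Big\lfloor\frac{\kappa\log D}{(2C+2)\log(2P)}\Big\rfloor
\asymp\frac{\log D}{\log\log D}.
\]
Then \eqref{eq:size} holds, and Lemma~\ref{lem:primes} provides $r$ split
primes in $(P,2P]$. Proposition~\ref{prop:accidental} gives
\[
\int_AF_1(s)F_5(s^2)\,ds=\int f_1\cdot\int f_5
+O\big(D^{-\delta/\log\log D}\big)
\]
for an absolute constant $\delta>0$. The integral over $t$ in
\eqref{eq:split} is treated in the same way.
\end{proof}

\section{Further comments}\label{sec:comments}

\subsection{Without the zero-free half-plane}
Propositions~\ref{prop:geometric} and~\ref{prop:accidental} do not depend on
Theorem~\ref{thm:qrh}. Consider a sequence of $D\in\mathbb{D}$ such that, for
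some $P=P(D)\leq\exp(\sqrt{\log D})$, the interval $(P,2P]$ contains at least
$(\log\log D)^2$ split primes. With $r=\lceil(\log\log D)^2\rceil$, the bounds
in both propositions tend to zero. So Conjecture~\ref{conj} holds along every
such sequence independently of Theorem~\ref{thm:qrh}.

\subsection{Subcollections}
Theorem~\ref{thm:packets} applies to each packet separately, and it requires
no relation between the six base points. In particular, the estimate in
Theorem~\ref{thm:main} holds for every union of $A^2$-orbits of good planes.
When $D$ is square-free, all planes are good.

\subsection{The error term}
We do not know whether Theorems~\ref{thm:main} and~\ref{thm:aes} hold with a
power saving. The proof of Proposition~\ref{prop:accidental} saves a power of
the number of divisors of $N$, and it requires $N\leq D$. Such an integer has
at most $D^{O(1/\log\log D)}$ divisors, so this argument cannot give more.

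\appendix
\section{Proof of Proposition \ref{prop:duke}}\label{app:duke}

The argument is the usual one through toric periods, as in \cite{CU}. Close
variants appear in \cite{BBR} and \cite[\S3]{Kim}. We give the details
because we need uniformity in the level, the conductor and the twist at the
same time.

\subsection{Twisted periods}
Write $\cO=\cO_\iota$ and $U=U_\iota(N)$. Let $\Delta=dc^2$ be the
discriminant of $\cO$, where $d$ is the discriminant of $E$. Then
$\Delta\mid4D$. Let $\eta$ be the quadratic character of $E$. We may assume
that $\int f=0$.

The function $f\circ x_\iota$ factors through
$\Pic(\cO)=A/\widehat\cO^\times$. For a character $\psi$ of $\Pic(\cO)$ with
$\psi^2=1$, put
\[
\Pi_\psi(f)=\int_Af(x_\iota(s))\psi(s)\,ds .
\]
For $\nu=1$ we must bound $\Pi_1(f)$, and for $\nu=2$ we must bound
$\sum_\psi\Pi_\psi(f)$. By genus theory there are $O(D^\eps)$ such characters.

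Fix $\psi$. Let $c_\psi\mid c$ be the least conductor of an order through
whose Picard group $\psi$ factors. Since $\psi$ is Galois invariant and
trivial on $\A_f^\times$, we have $\psi=\chi_1\circ\Nr$ for a Dirichlet
character $\chi_1$ with $\chi_1^2=1$. Put $\chi_2=\chi_1\eta$. The conductors
$q_1,q_2$ of $\chi_1,\chi_2$ satisfy
\begin{equation}\label{eq:conductors}
q_1q_2\leq|d|c_\psi^2 .
\end{equation}

We use the subconvexity theorem of Michel and Venkatesh
\cite[Thm.~1.1]{MV}. It states that there is an absolute constant
$\delta_0>0$ such that $L(\frac12,\pi)\ll C(\pi)^{1/4-\delta_0}$ for every
unitary automorphic representation $\pi$ of $\mathrm{GL}_1$ or
$\mathrm{GL}_2$ over $\Q$, where $C(\pi)$ is the analytic conductor. We may
assume that $\delta_0\leq1/8$.

As in Lemma~\ref{lem:hecke}, the orthogonal complement of the constants in
$L^2(X/U)$ is spanned by cusp forms and, for $B=\Mat_2$, by unitary
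Eisenstein series. We use orthonormal bases of pure tensors. We will show
that each basis element $\phi$, with Laplace eigenvalue $\lambda$, satisfies
\begin{equation}\label{eq:period}
\Pi_\psi(\phi)\ll Q^{O(1)}D^\eps|\Delta|^{-\delta_0},\qquad Q=N(2+\lambda).
\end{equation}

This suffices. The spectral expansion of $f$ converges locally uniformly, and
the part of the spectrum with $\lambda\leq V$ has spectral measure
$\ll(N(2+V))^{O(1)}$. We apply the Cauchy--Schwarz inequality and Parseval's
identity for a fixed large power of the Laplacian applied to $f$. For $\ell$
large enough this gives
$\Pi_\psi(f)\ll N^{O(1)}D^\eps|\Delta|^{-\delta_0}\cS(f)$. Since
$|\Delta|\geq D^{1/2}$, Proposition~\ref{prop:duke} follows with
$\kappa=\delta_0/3$.

\subsection{A local integral}
Give $T_p=E_p^\times/\Q_p^\times$ the Haar measure for which the image of
$\cO_{E,p}^\times$ has mass $1$. For $t\in T_p$ let $n(t)$ be the valuation
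of the norm of a representative in $\cO_p\setminus p\cO_p$. If
$R_p\cong\Mat_2(\Z_p)$, then $\iota(t)\in K_p\diag(p^{n(t)},1)K_p$. Put
$m=\ord_pc$ and $e=\ord_pc_\psi$.

\begin{lemma}\label{lem:local}
Let $\frac13\leq\sigma\leq\frac12$ and let $|\theta(n)|\leq p^{-\sigma n}$
for all $n\geq0$. Then
\[
\int_{T_p}\theta(n(t))\psi(t)\,dt\ll(m+1)\,p^{-e-2\sigma(m-e)}.
\]
\end{lemma}

\begin{proof}
For $i\geq0$ let $T^{(i)}$ be the image of $(\Z_p+p^i\cO_{E,p})^\times$. It
has mass at most $2p^{-i}$. We have $n=0$ on $T^{(m)}$, and $n=2(m-i)$ on
$T^{(i)}\setminus T^{(i+1)}$ for $0\leq i<m$. On each non-trivial coset of
$T^{(0)}$ the function $n$ is constant, equal to $2m+j$ for some $j\geq1$.
Each $j$ occurs for at most two cosets.

If $e=0$, the integral is therefore at most
\[
2\sum_{i=0}^mp^{-i-2\sigma(m-i)}+2\sum_{j\geq1}p^{-\sigma(2m+j)}
\ll(m+1)p^{-2\sigma m}.
\]
If $e\geq1$, then $\psi$ is trivial on $T^{(e)}$ and non-trivial on
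$T^{(e-1)}$. The function $n$ is constant on each non-trivial coset of
$T^{(e-1)}$, so these cosets contribute zero. The integral equals
\[
\int_{T^{(e)}}\theta(n(t))\,dt-\theta(2(m-e+1))\vol(T^{(e)})
\ll\sum_{i=e}^mp^{-i-2\sigma(m-i)}.
\]
As $2\sigma\leq1$, the term $i=e$ is the largest.
\end{proof}

\subsection{Cusp forms}
Let $\phi=\otimes_v\phi_v$ be a cuspidal basis element with unit vectors
$\phi_v$. Let $\pi$ be the corresponding cuspidal representation of
$\mathrm{PGL}_2$. Then $C(\pi)\ll Q^{O(1)}$. Put
\[
I_p=\int_{T_p}\langle\iota(t)\phi_p,\phi_p\rangle\psi(t)\,dt .
\]
Waldspurger's formula (\cite{Wald}, in the form \cite[Thm.~1.4]{YZZ}) gives
\begin{equation}\label{eq:wald}
|\Pi_\psi(\phi)|^2\ll
\frac{|L(\frac12,\pi\otimes\chi_1)L(\frac12,\pi\otimes\chi_2)|}
{|d|^{1/2}L(1,\eta)^2L(1,\pi,\mathrm{Ad})}\prod_{p\mid2DN}C_1|I_p| .
\end{equation}
Here all $L$-functions are finite Euler products. The factor $|d|^{-1/2}$
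compares our local measures with the Tamagawa measure. The real place
contributes a constant, since $\phi$ is $K_\infty$-invariant. The absolute
constant $C_1$ accounts for the local $L$-factors, which are bounded above
and below by \cite{KS}.

We estimate $I_p$ in three cases.
\begin{itemize}
\item Let $p\nmid N$ and $R_p\cong\Mat_2(\Z_p)$. The matrix coefficient is
the spherical function, which is
$\ll(n(t)+1)p^{-25n(t)/64}\ll p^{-n(t)/3}$. By Lemma~\ref{lem:local},
$I_p\ll(m+1)p^{-e-2(m-e)/3}$.
\item Let $B=\HH$ and $p=2$. Then $E_2$ is a field, so $|I_2|\leq2$. Also
$m\leq1$, because $R_2$ has index two in the maximal order. So the same bound
holds.
\item Let $p\mid N$, so that $m=0$. Since $7/64<1/4$, the representation
$\pi_p\otimes\pi_p$ is tempered. The bound of \cite{CHH} applied to
$\phi_p\otimes\phi_p$ gives
\[
|\langle\iota(t)\phi_p,\phi_p\rangle|^2\leq[K_p:U_p]\,(n(t)+1)\,p^{-n(t)/2}.
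\]
Hence $I_p\ll[K_p:U_p]^{1/2}$.
\end{itemize}
The product in \eqref{eq:wald} is thus
$\ll N^{O(1)}D^\eps c_\psi^{-1}(c/c_\psi)^{-2/3}$.

We have $L(1,\eta)\gg D^{-\eps}$ by Siegel's theorem and
$L(1,\pi,\mathrm{Ad})\gg Q^{-O(1)}$ by \cite{HL}. Also
$C(\pi\otimes\chi_i)\ll C(\pi)q_i^2$. By subconvexity and
\eqref{eq:conductors},
\[
|\Pi_\psi(\phi)|^2\ll Q^{O(1)}D^\eps(|d|c_\psi^2)^{-2\delta_0}
(c/c_\psi)^{-2/3}\leq Q^{O(1)}D^\eps|\Delta|^{-2\delta_0}.
\]
This proves \eqref{eq:period} for cusp forms.

\subsection{Eisenstein series}
Let $B=\Mat_2$. Let $\mathcal{E}_z$ be the Eisenstein series of a flat
section $\phi_z=\otimes_v\phi_{z,v}$ which is invariant under $K_\infty U$
and satisfies
\[
\phi_z\Big(\begin{pmatrix}a&*\\0&b\end{pmatrix}g\Big)
=\chi(a/b)\,|a/b|^z\,\phi_z(g).
\]
Here $\chi$ is a Dirichlet character of conductor dividing $N$, and each
$\phi_{z,v}$ has norm one on the maximal compact subgroup. We need
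\eqref{eq:period} for $\Re z=\frac12$.

The group $\iota(E^\times)/\Q^\times$ acts simply transitively on the
rational projective line. For $\Re z>1$ the period therefore unfolds:
\begin{equation}\label{eq:unfold}
\Pi_\psi(\mathcal{E}_z)=\frac{\phi_{z,\infty}(g_\infty)}{h'}
\prod_p\int_{T_p}\phi_{z,p}(\iota(t))\psi(t)\,dt .
\end{equation}
Here $g_\infty$ moves the base point of $\mathcal{D}$ to
$\iota(\sqrt{-D})/\sqrt D$, and
$h'=2|\Pic(\cO_E)|/|\cO_E^\times|\gg|d|^{1/2}D^{-\eps}$.

Let $H_v(g)=|\det g|_v/\|(0,1)g\|_v^2$. Identify $E$ with the space of
rational row vectors by $a\mapsto(0,1)\iota(a)$. Then $\Z^2$ is a lattice
with multiplier ring $\cO$, so its completion is $s_0\widehat\cO$ for some
idele $s_0$. The number $H_\infty(g_\infty)$ is the covolume of this lattice
in $\mathbb{C}$. Hence
\[
H_p(\iota(s_0t))=|\Nr s_0|_p\,p^{-n(t)},\qquad
H_\infty(g_\infty)\prod_p|\Nr s_0|_p=\tfrac12|\Delta|^{1/2}.
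\]

Substitute $s_0t$ for $t$ in \eqref{eq:unfold}. This produces an overall
factor of absolute value $(\frac12|\Delta|^{1/2})^{\Re z}$. For $p\nmid N$
the remaining local integral is
\[
\int_{T_p}(\chi_p(p)p^{-z})^{n(t)}\psi(t)\,dt .
\]
For $p\nmid2DN$ this equals
$L_p(z,\chi\chi_1)L_p(z,\chi\chi_2)/L_p(2z,\chi^2)$. The finitely many other
local integrals converge absolutely for $\Re z>0$, so the identity continues
to $\Re z=\frac12$.

On this line, Lemma~\ref{lem:local} with $\sigma=\frac12$ bounds the local
integral by $O((m+1)p^{-m})$ when $p\nmid N$. When $p\mid N$, we have
$|\phi_{z,p}|\leq[K_p:U_p]^{1/2}H_p^{1/2}$, so the local integral is
$O([K_p:U_p]^{1/2})$. Therefore
\[
\Pi_\psi(\mathcal{E}_z)\ll N^{O(1)}D^\eps\,\frac{|\Delta|^{1/4}}{|d|^{1/2}c}
\cdot\frac{|L(z,\chi\chi_1)L(z,\chi\chi_2)|}{|L(2z,\chi^2)|}.
\]
The denominator $|L(2z,\chi^2)|$ is $\gg Q^{-O(1)}$ by the classical bounds
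on the edge of the critical strip. By subconvexity and
\eqref{eq:conductors}, the product of the two other $L$-values is
$\ll Q^{O(1)}|\Delta|^{1/4-\delta_0}$. Since $|d|^{1/2}c=|\Delta|^{1/2}$,
this proves \eqref{eq:period} for Eisenstein series and completes the proof
of Proposition~\ref{prop:duke}. \qed

\begin{thebibliography}{AAW}

\bibitem[AAW]{AAW} M.~Aka, K.~Andritsch and A.~Wieser, \emph{Planes in
quadratic $4$-space and associated shapes of lattices}, arXiv:2606.03472.

\bibitem[AES]{AES} M.~Aka, M.~Einsiedler and U.~Shapira, \emph{Integer points
on spheres and their orthogonal lattices}, Invent. Math. \textbf{206} (2016),
379--396.

\bibitem[AEW]{AEW} M.~Aka, M.~Einsiedler and A.~Wieser, \emph{Planes in
four-space and four associated CM points}, Duke Math. J. \textbf{171} (2022);
arXiv:1901.05833.

\bibitem[BB]{BB} V.~Blomer and F.~Brumley, \emph{Simultaneous
equidistribution of toric periods and fractional moments of $L$-functions},
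J. Eur. Math. Soc. \textbf{26} (2024), 2745--2796.

\bibitem[BBR]{BBR} V.~Blomer, F.~Brumley and M.~Radziwi\l\l, \emph{Joint
Linnik problems}, arXiv:2603.05609.

\bibitem[CU]{CU} L.~Clozel and E.~Ullmo, \emph{\'Equidistribution de mesures
alg\'ebriques}, Compos. Math. \textbf{141} (2005), 1255--1309.

\bibitem[CHH]{CHH} M.~Cowling, U.~Haagerup and R.~Howe, \emph{Almost $L^2$
matrix coefficients}, J. Reine Angew. Math. \textbf{387} (1988), 97--110.

\bibitem[Cox]{Cox} D.~Cox, \emph{Primes of the form $x^2+ny^2$}, Wiley, 1989.

\bibitem[Duk]{Duke} W.~Duke, \emph{Hyperbolic distribution problems and
half-integral weight Maass forms}, Invent. Math. \textbf{92} (1988), 73--90.

\bibitem[EL]{EL} M.~Einsiedler and E.~Lindenstrauss, \emph{Joinings of higher
rank torus actions on homogeneous spaces}, Publ. Math. IH\'ES \textbf{129}
(2019), 83--127.

\bibitem[Gow]{Gowers} W.~T.~Gowers, \emph{A new proof of Szemer\'edi's
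theorem}, Geom. Funct. Anal. \textbf{11} (2001), 465--588.

\bibitem[HL]{HL} J.~Hoffstein and P.~Lockhart, \emph{Coefficients of Maass
forms and the Siegel zero}, Ann. of Math. \textbf{140} (1994), 161--181.

\bibitem[IK]{IK} H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory},
Amer. Math. Soc., 2004.

\bibitem[KS]{KS} H.~Kim and P.~Sarnak, \emph{Refined estimates towards the
Ramanujan and Selberg conjectures}, Appendix 2 to H.~Kim, J. Amer. Math. Soc.
\textbf{16} (2003), 139--183.

\bibitem[Kim]{Kim} K.-S.~Kim, \emph{Mixing of ring class packets on
quaternionic quotients}, arXiv:2612.43346.

\bibitem[Liu]{Liu} B.~Liu, \emph{Improved zero-free half-planes for the
quasi-Riemann hypothesis}, arXiv:2610.12234.

\bibitem[MV]{MV} Ph.~Michel and A.~Venkatesh, \emph{The subconvexity problem
for $\mathrm{GL}_2$}, Publ. Math. IH\'ES \textbf{111} (2010), 171--271.

\bibitem[OAI]{OAI} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free
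half-plane $\Re s>7/8$}, preprint, 30 September 2026,
\texttt{github.com/openai/math}.

\bibitem[Wal]{Wald} J.-L.~Waldspurger, \emph{Sur les valeurs de certaines
fonctions $L$ automorphes en leur centre de sym\'etrie}, Compositio Math.
\textbf{54} (1985), 173--242.

\bibitem[YZZ]{YZZ} X.~Yuan, S.-W.~Zhang and W.~Zhang, \emph{The Gross--Zagier
formula on Shimura curves}, Ann. of Math. Studies 184, Princeton Univ. Press,
2013.

\end{thebibliography}

\end{document}
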